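\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1.00in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\id}{\operatorname{id}}
\DeclareMathOperator{\E}{\mathbb{E}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\begin{document}

\title{A Nearly Tight Lower Bound for Quantum Distributed MIS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the round complexity of the \emph{Maximal Independent Set} (MIS) problem in the quantum-LOCAL model up to a factor of $O(\log\log n)$. This answers a question of Khoury and Schild [arXiv'26].

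Luby's algorithm and the parallel randomized greedy algorithm both find an MIS of an $n$-node graph in $O(\log n)$ rounds. Khoury and Schild recently showed that every classical algorithm needs $\Omega(\log n/\log\log n)$ rounds. Their proof uses a conditional independence that fails in the presence of entanglement. For quantum algorithms, the best bound remained the $\Omega(\sqrt{\log n/\log\log n})$ of Kuhn, Moscibroda, and Wattenhofer [PODC'04, JACM'16].

We prove a lower bound of $\Omega(\log n/\log\log n)$ for all \emph{non-signaling} processes, and hence for quantum algorithms with arbitrary prior entanglement. Below this number of rounds, the success probability is at most $n^{-1/8}$. The same number of rounds is needed for maximal matching in hypergraphs of polylogarithmic rank. The proof is elementary, and it also gives a short proof of the classical bound.
\end{abstract}

\section{Introduction and Related Work}

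Computing a Maximal Independent Set (MIS) is the basic symmetry breaking task of parallel and distributed computing, and many other tasks reduce to it \cite{Luby86,Linial92}. We study it in the LOCAL model \cite{Linial92}. The nodes of an $n$-node graph exchange messages of unbounded size with their neighbors in synchronous rounds, and at the end each node announces whether it belongs to the set.

Two simple randomized algorithms solve the problem in logarithmic time. One is the algorithm of Luby \cite{Luby86} and of Alon, Babai, and Itai \cite{ABI86}. The other is the \emph{parallel randomized greedy} algorithm, which fixes a single random order and repeatedly selects the local minima. Blelloch, Fineman, and Shun \cite{BFS12} bounded its running time by $O(\log^2 n)$, and Fischer and Noever \cite{FN18} showed that the right answer is $\Theta(\log n)$. This settles one algorithm. It leaves open whether long chains of dependencies are a feature of that algorithm or of the problem.

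Lower bounds for the problem have come slowly. After Linial's $\Omega(\log^* n)$ bound \cite{Linial92}, Kuhn, Moscibroda, and Wattenhofer \cite{KMW16} proved a bound of $\Omega(\sqrt{\log n/\log\log n})$, which stood for two decades. Balliu et al.\ \cite{BBHORS21} obtained $\Omega(\log n/\log\log n)$ for deterministic algorithms. For randomized algorithms, Khoury and Schild first reached $\Omega(\sqrt{\log n})$ \cite{KS25} and very recently $\Omega(\log n/\log\log n)$ \cite{KS26}.

In the \emph{quantum-LOCAL} model, nodes also store and exchange qubits. This can save many rounds \cite{LNR19}, even for locally checkable problems \cite{BBC25}. The usual way to limit quantum algorithms is to use nothing but causality: after $T$ rounds, the joint distribution of the outputs of a set of nodes depends only on the part of the graph within distance about $T$ of that set. Processes with this property are called \emph{non-signaling} \cite{GKM09,AF14,CDG24}. The bound of \cite{KMW16} holds for them \cite{GKM09}, and to our knowledge it is the best quantum lower bound known for MIS.

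The proof in \cite{KS26} is of a different kind. It is a round elimination argument, and it uses that two neighbors have independent outputs once the information they share is fixed. This fails for entangled nodes. In their list of open problems, Khoury and Schild ask for the quantum complexity of MIS and write:
\begin{center}
\emph{``It is unclear if this lower bound applies to quantum LOCAL, even on our hard instance.''}
\end{center}

\subsection{Our Results}

We show that causality alone forces a nearly logarithmic number of rounds. An \emph{outcome of locality $T$} is a non-signaling process as above; see Definition~\ref{def:outcome}.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$ there is an $n$-node graph $G$ with the following property. If identifiers are assigned uniformly at random, then every outcome of locality
\[
T\le \frac{\log n}{100\log\log n}
\]
produces an MIS of $G$ with probability at most $n^{-1/8}$. In particular, MIS requires $\Omega(\log n/\log\log n)$ rounds in the quantum-LOCAL model, even with shared randomness and prior entanglement.
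\end{theorem}

So no quantum algorithm is faster than Luby's algorithm or parallel randomized greedy by more than a factor of $O(\log\log n)$. The theorem concerns a single graph, so it also holds if all nodes know $G$ up to isomorphism.

For classical algorithms, the order of the bound is due to \cite{KS26}. There, Theorem~\ref{thm:main} gives a much shorter proof, and it lowers the success probability from $o(1)$ to polynomially small. We do not remove the factor $\log\log n$, in either model.

In Section~\ref{sec:corollaries}, we derive a bound in terms of the maximum degree, a bound for independent sets that may leave $n^{1-\eps}$ nodes undominated, and a bound for maximal matching in hypergraphs of polylogarithmic rank. To our knowledge, the last of these is new for classical randomized algorithms as well.

\subsection{Overview of Our Method}

Our proof follows the plan of Kuhn, Moscibroda, and Wattenhofer \cite{KMW16}. They split the vertices into about $k$ levels. Every solution must essentially use the bottom level, but it takes about $k$ rounds to recognize this level, since the levels can only be identified one at a time from the top.

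The price is the size of the graph. A bottom vertex has to escape all other levels at once, so each level may threaten it only with small probability. For this, the degrees grow geometrically from one level to the next and reach $2^{\Omega(k)}$. To hide the levels, the graph is then given girth $\Omega(k)$, which takes $2^{\Omega(k^2)}$ vertices. This is where the square root comes from.

Khoury and Schild \cite{KS26} had the idea of requiring high girth only of a \emph{skeleton} of small degree, whose nodes are then replaced by large cliques. We use this idea too. They join adjacent cliques by random bipartite graphs. We instead build a hierarchy of $k$ levels \emph{inside} the cliques, on a skeleton of degree $\poly(k)$, using the following ideas.

\begin{enumerate}[(i),topsep=2pt]
\item Each clique belongs to an \emph{agent}. A vertex of the clique is a vector $x\in\F_q^k$ together with a choice of one \emph{resource} for each level. The level of the vertex is the position of the last nonzero coordinate of $x$. Two vertices of level $a$ are adjacent if they choose the same level-$a$ resource. An independent set therefore has no more level-$a$ vertices than there are level-$a$ resources.

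\item At a level-$a$ resource, the zero vector is in conflict only with vertices of level $a+1$. There are slightly fewer resources of level $a+1$ than of level $a$, so some level-$a$ resources always stay available to it. Since a resource is chosen \emph{separately for each level}, the threats from different levels do not add up. This lets the numbers of resources form an arithmetic progression instead of a geometric one, and it keeps the degree of the skeleton polynomial in $k$.

\item The conflicts are invariant under certain translations of the vectors. A translation at one agent can be compensated at its neighbors by translations that reach at most one coordinate further. Only the last coordinate is rigid. Hence it takes about $k$ steps to tell the zero vector from other vectors of low level. Pushing a local symmetry outward until it meets an obstruction is reminiscent of the construction of Cai, F\"urer, and Immerman \cite{CFI92}.
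\end{enumerate}

\paragraph{Proof Outline} By (i) and (ii), every MIS selects the zero vector at most agents. By (iii), a process of small locality selects the zero vector of an agent exactly as often as each of many other vectors. All of these lie in one clique, so each is selected rarely. The cliques and the skeleton both have size $k^{O(k)}$, which allows $k=\Theta(\log n/\log\log n)$.

\subsection{Notation}

We write $[k]:=\{1,\dots,k\}$, and logarithms are to base $2$. For a set $S$ of vertices, $B_\rho(S)$ is the set of vertices within distance $\rho$ of $S$. The \emph{$\rho$-view} of a vertex $v$ is the subgraph induced by $B_\rho(\{v\})$, rooted at $v$.

For a prime $q$, we let $e_1,\dots,e_k$ be the standard basis of $\F_q^k$. We use the conventions $e_{k+1}:=0$ and $x_{k+1}:=0$ for all $x\in\F_q^k$. The \emph{level} of a vector is $\lev(x):=\max\{i\colon x_i\neq0\}$, with $\lev(0):=0$. Exactly $q^j$ vectors have level at most $j$.

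\section{Proof of Theorem~\ref{thm:main}: Lower Bound}

\subsection{Framework}

We first define the processes to which the lower bound applies, and then the graph on which they fail.

\paragraph{Non-Signaling Outcomes} An \emph{$n$-node network} is a graph on the vertex set $[n]$. The names of the vertices serve as identifiers.

\begin{definition}\label{def:outcome}
An \emph{outcome} assigns to every $n$-node network a probability distribution over sets $I\subseteq[n]$. It has \emph{locality $T$} if the following holds for all $S\subseteq[n]$. Whenever the subgraphs induced by $B_T(S)$ in two networks are identical, $I\cap S$ has the same distribution in both networks.
\end{definition}

Every $T$-round quantum-LOCAL algorithm defines an outcome of locality at most $T+1$, even if the nodes start from an arbitrary entangled state that does not depend on the graph \cite{GKM09}. The reason is that operations outside the backward light cone of $S$ do not change the reduced state of $S$. The additional unit allows nodes to know the identifiers of their neighbors from the start; we order ports by these identifiers. Deterministic and randomized algorithms are special cases.

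To \emph{run} an outcome on an $n$-vertex graph $G$, we choose a uniformly random bijection $\id\colon V(G)\to[n]$, draw $I$ for the resulting network, and regard $I$ as a subset of $V(G)$. We let $J$ be the set of vertices in $I$ that have no neighbor in $I$. Then $J$ is always independent, and $J=I$ if $I$ is independent. The next lemma is the only place where locality is used.

\begin{lemma}\label{lem:views}
Run an outcome of locality $T$ on $G$. If two vertices $v$ and $v'$ have isomorphic $(T+1)$-views, then $\Pr[v\in J]=\Pr[v'\in J]$.
\end{lemma}

\begin{proof}
Extend the isomorphism from the view of $v$ to the view of $v'$ arbitrarily to a permutation $\sigma$ of $V(G)$. For a bijection $\id$, let $\id':=\id\circ\,\sigma^{-1}$ and
\[
S:=\id\big(B_1(\{v\})\big)=\id'\big(B_1(\{v'\})\big).
\]
In the networks given by $\id$ and $\id'$, the subgraphs induced by $B_T(S)$ are identical. So $I\cap S$ has the same distribution in both. The event $v\in J$ in the first network and the event $v'\in J$ in the second both say that $I\cap S=\{\id(v)\}$, and hence have the same probability. Since $\id'$ is uniform when $\id$ is, averaging proves the claim.
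\end{proof}

\paragraph{The Skeleton} Fix an integer $k\ge2$, and set
\[
w:=(4k)^2 \qquad\text{and}\qquad M:=w^{8k}.
\]
The following lemma is a routine application of the probabilistic method. We prove it in Appendix~\ref{app:skeleton}.

\begin{lemma}\label{lem:skeleton}
There is a bipartite graph $H$ between a set $A$ of \emph{agents} and a set of \emph{resources}, which is partitioned into levels $R_1,\dots,R_k$, with the following properties.
\begin{enumerate}[label=\textnormal{(S\arabic*)},topsep=2pt,itemsep=0pt]
\item $|R_a|=(k+1-a)M$ for all $a\in[k]$, and $14k^2M\le|A|\le16k^2M$.
\item Every agent has exactly $w$ neighbors in each $R_a$, and every resource has at most $w^4$ neighbors.
\item $H$ has no cycle of length at most $4k$.
\item For every $a\in[k]$ and every $F\subseteq R_a$ with $|F|\ge M$, at most $kM$ agents have no neighbor in $F$.
\end{enumerate}
\end{lemma}

We call the neighbors of a resource its \emph{members}, and write $R_a(u)$ for the set of neighbors of an agent $u$ in $R_a$. The \emph{distance} between two agents is half their distance in $H$.

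\paragraph{The Hard Graph} Let $q$ be a prime with $w^4\le q\le2w^4$. By (S2), every resource $r$ can assign pairwise distinct \emph{slopes} $s_r(u)\in\F_q$ to its members $u$.

\begin{definition}\label{def:clash}
Let $u\neq v$ be members of $r\in R_a$, let $\lambda:=s_r(u)-s_r(v)\neq0$, and let $x,y\in\F_q^k$. The pairs $(u,x)$ and $(v,y)$ \emph{clash at $r$} if
\begin{enumerate}[label=\textnormal{(C\arabic*)},topsep=2pt,itemsep=0pt]
\item $x_i=y_i$ for all $i\ge a+2$, and
\item $y_{a+1}-x_{a+1}\notin\{\lambda x_a,\ \lambda y_a\}$.
\end{enumerate}
\end{definition}

This relation is symmetric, because exchanging the two pairs negates all three quantities in (C2).

\begin{definition}\label{def:graph}
The vertices of $G_k$ are the triples $(u,x,z)$ with $u\in A$, $x\in\F_q^k$, and $z\in R_1(u)\times\dots\times R_k(u)$. Two distinct vertices $(u,x,z)$ and $(v,y,z')$ are adjacent if
\begin{enumerate}[label=\textnormal{(\roman*)},topsep=2pt,itemsep=0pt]
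\item $u=v$, or
\item $u\ne v$, and for some $a\in[k]$ we have $z_a=z'_a$ and the pairs $(u,x)$ and $(v,y)$ clash at $z_a$.
\end{enumerate}
\end{definition}

We write $C_u$ for the clique formed by the vertices of agent $u$. The \emph{level} of $(u,x,z)$ is $\lev(x)$, and $V_0$ is the set of vertices of level $0$. The coordinates serve only to describe the graph; they are not given to the nodes. Since $|A|\le wM$ and $qw\le w^6$,
\begin{equation}\label{eq:size}
|V(G_k)|=|A|\cdot(qw)^k\le w^{8k+1}\cdot w^{6k}\le w^{15k}=(4k)^{30k}.
\end{equation}

\subsection{Proof Outline}

Theorem~\ref{thm:main} follows from the next statement by choosing $k$ as large as \eqref{eq:size} allows.

\begin{theorem}\label{thm:quant}
Let $G$ be the disjoint union of $G_k$ and any other graph. Run an outcome of locality $T\le k-2$ on $G$, and let $j:=k-T-2$. Then
\[
\E\big[|J\cap V_0|\big]\le|A|\cdot q^{-j}
\qquad\text{and}\qquad
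\Pr[I\text{ is an MIS of }G]\le\tfrac76\cdot q^{-j}.
\]
\end{theorem}

Its proof rests on two combinatorial properties of $G_k$. The first is that no independent set can dominate $V_0$ from the outside.

\begin{lemma}\label{lem:forcing}
Let $J$ be any independent set of $G_k$. For at least $\frac67|A|$ agents $u$, some vertex of $C_u\cap V_0$ has no neighbor in $J$.
\end{lemma}

The second is that $V_0$ cannot be recognized locally.

\begin{lemma}\label{lem:hiding}
Let $\rho,j\ge0$ be integers with $\rho+j\le k-1$, and let $t\in\F_q^k$ have level at most $j$. For every vertex $(u,x,z)$ of $G_k$, the $\rho$-views of $(u,x,z)$ and $(u,x+t,z)$ are isomorphic.
\end{lemma}

We prove these lemmas in Sections~\ref{sec:forcing} and~\ref{sec:hiding}.

\subsection{Proofs of Theorems~\ref{thm:quant} and~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Fix an agent $u$. By Lemma~\ref{lem:hiding} with $\rho=T+1$ and by Lemma~\ref{lem:views},
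\[
\Pr[(u,0,z)\in J]=\Pr[(u,t,z)\in J]
\]
for every $z$ and for each of the $q^j$ vectors $t$ of level at most $j$. We sum over $z$ and $t$. Since $J$ is independent and $C_u$ is a clique,
\[
q^j\cdot\E\big[|J\cap C_u\cap V_0|\big]
=\sum_{z}\ \sum_{t\colon\lev(t)\le j}\Pr[(u,t,z)\in J]
\le\E\big[|J\cap C_u|\big]\le1.
\]
Summing over all agents gives the first claim.

If $I$ is an MIS of $G$, then $J=I$, and every vertex without a neighbor in $J$ belongs to $J$. Lemma~\ref{lem:forcing}, applied to $J\cap V(G_k)$, then gives $|J\cap V_0|\ge\frac67|A|$. The second claim follows by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k$ be the largest integer with $(4k)^{30k}\le n$. Then
\[
\log n=(1+o(1))\cdot30k\log(4k)
\qquad\text{and}\qquad
k=(1+o(1))\cdot\frac{\log n}{30\log\log n}.
\]
By \eqref{eq:size}, we can add isolated vertices to $G_k$ to obtain a graph $G$ with exactly $n$ vertices. For large $n$, the assumption on $T$ gives $j=k-T-2\ge k/2$. As $q\ge w^4=(4k)^8$, Theorem~\ref{thm:quant} bounds the success probability by
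\[
\tfrac76\cdot(4k)^{-4k}=n^{-2/15+o(1)}\le n^{-1/8}. \qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:forcing}: Forcing Level Zero}\label{sec:forcing}

\begin{proof}
For $a\in[k]$, let $J_a$ be the set of vertices of level $a$ in $J$.

\paragraph{Each Level Limits Itself} We claim that
\begin{equation}\label{eq:limit}
|J_a|\le|R_a|\qquad\text{for all }a\in[k].
\end{equation}
Otherwise, $J_a$ contains two distinct vertices $(u,x,z)$ and $(v,y,z')$ with $z_a=z'_a$. They belong to different agents, as $C_u$ is a clique. All coordinates of $x$ and $y$ after the $a^{\text{th}}$ are zero. Hence (C1) holds and $y_{a+1}-x_{a+1}=0$. Since $\lambda$, $x_a$, and $y_a$ are nonzero, (C2) holds as well. So the two vertices are adjacent, a contradiction.

Call an agent \emph{occupied} if its clique contains a vertex of $J$ of positive level. By \eqref{eq:limit} and (S1), the number of occupied agents is at most $\sum_a|R_a|\le k^2M$.

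\paragraph{Only the Next Level Interferes} Suppose that $(u,0)$ and $(v,y)$ clash at a resource in $R_a$. By (C1), we have $y_i=0$ for all $i\ge a+2$. By (C2) with $x=0$, we have $y_{a+1}\neq0$. Thus
\begin{equation}\label{eq:next}
a\le k-1\qquad\text{and}\qquad\lev(y)=a+1.
\end{equation}

\paragraph{Free Resources} For $a\le k-1$, call $r\in R_a$ \emph{free} if no vertex $(v,y,z')\in J_{a+1}$ has $z'_a=r$. Call all resources in $R_k$ free. Each vertex of $J_{a+1}$ chooses only one resource in $R_a$. So by \eqref{eq:limit} and (S1), for $a\le k-1$ the number of free resources in $R_a$ is at least
\[
|R_a|-|J_{a+1}|\ge|R_a|-|R_{a+1}|=M.
\]
For $a=k$, this number is $|R_k|=M$. Call an agent $u$ \emph{blocked} if, for some $a$, no resource in $R_a(u)$ is free. By (S4), applied to each level, at most $k^2M$ agents are blocked.

\paragraph{Wrap-Up} By (S1), at most $2k^2M\le\frac17|A|$ agents are occupied or blocked. Let $u$ be any other agent. If $J$ contains a vertex of $C_u$, then this vertex has level $0$, and it has no neighbor in $J$ because $J$ is independent.

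Otherwise, choose a free resource $z_a\in R_a(u)$ for every $a\in[k]$, and consider the vertex $(u,0,z)$. A neighbor $(v,y,z')\in J$ would have $v\neq u$. So for some $a$ we would have $z'_a=z_a$ and a clash at $z_a$. By \eqref{eq:next}, this neighbor would lie in $J_{a+1}$, which is impossible since $z_a$ is free. Hence $(u,0,z)$ has no neighbor in $J$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:hiding}: Hiding Level Zero}\label{sec:hiding}

\begin{proof}
Let $U$ be the set of agents within distance $\rho$ of $u$, and let $G_U$ be the subgraph of $G_k$ induced by their cliques. Every edge of $G_k$ stays in one clique or joins the cliques of two agents at distance $1$. So the $\rho$-view of a vertex of $C_u$ is the same in $G_U$ as in $G_k$. It therefore suffices to find an automorphism of $G_U$ that maps $(u,x,z)$ to $(u,x+t,z)$.

\paragraph{Propagating the Translation} The vertices of $H$ within distance $2\rho+1$ of $u$ induce a tree. Indeed, an edge among them that is not in a breadth-first search tree would close a cycle of length at most $4\rho+3<4k$, contradicting (S3). We root this tree at $u$. It contains all agents in $U$ and all their resources.

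We define vectors $t^v\in\F_q^k$ for $v\in U$ from the root downward. Let $t^u:=t$. If $v\in U$ is a child of a resource $r\in R_a$, and $p$ is the parent of $r$, let
\begin{equation}\label{eq:shift}
t^v:=t^p+\big(s_r(p)-s_r(v)\big)\,t^p_a\,e_{a+1}.
\end{equation}
The added term vanishes unless $a\le\lev(t^p)$, so $\lev(t^v)\le\lev(t^p)+1$. By induction, $\lev(t^v)\le j+\rho\le k-1$ for all $v\in U$. In particular,
\begin{equation}\label{eq:top}
t^v_k=0\qquad\text{for all }v\in U.
\end{equation}

\paragraph{Clashes Are Preserved} Let $v,v'\in U$ be distinct members of $r\in R_a$, and let $p$ be the parent of $r$. Every member of $r$ in $U$ is either $p$ or a child of $r$, and \eqref{eq:shift} holds trivially for $p$ itself. So \eqref{eq:shift} holds for both $v$ and $v'$. With $\theta:=t^p_a$ and $\lambda:=s_r(v)-s_r(v')$, we obtain
\[
t^v_a=t^{v'}_a=\theta
\qquad\text{and}\qquad
t^{v'}-t^v=\lambda\theta\,e_{a+1}.
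\]
We claim that for all $y,y'\in\F_q^k$,
\begin{equation}\label{eq:invariant}
(v,y),\,(v',y')\text{ clash at }r
\quad\Longleftrightarrow\quad
(v,y+t^v),\,(v',y'+t^{v'})\text{ clash at }r.
\end{equation}
The vectors $t^v$ and $t^{v'}$ agree in all coordinates $i\ge a+2$, so (C1) is unaffected. Condition (C2) compares $y'_{a+1}-y_{a+1}$ with $\lambda y_a$ and $\lambda y'_a$. If $a\le k-1$, the translation adds $\lambda\theta$ to each of these three quantities. If $a=k$, then $\theta=0$ by \eqref{eq:top}, and none of them changes. In both cases (C2) is unaffected, which proves \eqref{eq:invariant}.

\paragraph{Wrap-Up} Consider the map $(v,y,z')\mapsto(v,y+t^v,z')$ on the vertices of $G_U$. It permutes each clique and does not change the chosen resources. By \eqref{eq:invariant}, it preserves both edges and non-edges between different cliques. So it is an automorphism of $G_U$, and it maps $(u,x,z)$ to $(u,x+t,z)$.
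\end{proof}

\section{Corollaries}\label{sec:corollaries}

All bounds in this section hold for non-signaling outcomes, and hence for classical and quantum algorithms alike. As before, identifiers are assigned uniformly at random.

\subsection{Dependence on the Degree}

On graphs of maximum degree $\Delta$, an MIS can be found in $O(\log\Delta)+\poly(\log\log n)$ rounds \cite{Ghaffari16,RG20}. The bound $\Omega(\log\Delta/\log\log\Delta)$ of \cite{KMW16} requires $\log\Delta=O(\sqrt{\log n\log\log n})$. Our construction extends it to all degrees.

\begin{corollary}
For all sufficiently large $\Delta$ and all $n\ge\Delta$, there is an $n$-node graph of maximum degree at most $\Delta$ on which every outcome of locality $T\le\log\Delta/(100\log\log\Delta)$ produces an MIS with probability at most $\Delta^{-1/8}$.
\end{corollary}

\begin{proof}
Take the largest $k$ with $(4k)^{30k}\le\Delta$, and add isolated vertices to $G_k$ until there are $n$ vertices. The calculation in the proof of Theorem~\ref{thm:main} applies with $\Delta$ in place of $n$.
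\end{proof}

\subsection{Nearly Maximal Independent Sets}

A vertex is \emph{undominated} if it is neither in the independent set nor adjacent to it. The problem stays hard if polynomially many vertices may remain undominated.

\begin{corollary}
Fix $\eps\in(0,1]$. For all sufficiently large $n$, there is an $n$-node graph on which every outcome of locality $T\le\eps\log n/(100\log\log n)$ that always produces an independent set leaves at least $n^{1-\eps}$ vertices undominated in expectation.
\end{corollary}

\begin{proof}
Take the largest $k$ with $(4k)^{30k}\le n^\eps$. Form the graph from $\lfloor n^{1-\eps}\rfloor\ge n^{1-\eps}/2$ disjoint copies of $G_k$ and isolated vertices. For large $n$, we have $j=k-T-2\ge1$.

In each copy, at least $\frac67|A|$ vertices of $V_0$ have no neighbor in $I$, by Lemma~\ref{lem:forcing}. By Theorem~\ref{thm:quant}, the expected number of them that belong to $I$ is at most $|A|/q\le\frac17|A|$. So each copy contains at least $\frac57|A|\ge2$ undominated vertices in expectation.
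\end{proof}

\subsection{Hypergraph Maximal Matching}

A \emph{matching} in a hypergraph is a set of disjoint hyperedges, and the \emph{rank} is the largest size of a hyperedge. Maximal matching in hypergraphs of small rank is a common intermediate step in distributed algorithms \cite{FGK17}. Here the network is the incidence graph. Its nodes are the elements and the hyperedges, every node knows its type, and the hyperedges announce the output. In Definition~\ref{def:outcome}, identical subgraphs must then also agree in the types of their nodes.

For rank $2$, the best known randomized lower bound is $\Omega(\sqrt{\log n})$ \cite{KS25}. A nearly logarithmic bound holds once the rank is polylogarithmic. The reason is that a clash depends on only two coordinates of each vector, apart from a test for equality.

\begin{corollary}
There is a constant $c>0$ such that, for all sufficiently large $n$, there is a hypergraph with $n$ nodes and rank at most $\log^{26}n$ on which every outcome of locality $T\le c\log n/\log\log n$ produces a maximal matching with probability at most $n^{-c}$.
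\end{corollary}

\begin{proof}
Whether $(u,x)$ and $(v,y)$ clash at $r\in R_a$ depends only on the suffixes $x_{\ge a}:=(x_a,\dots,x_k)$ and $y_{\ge a}$. We create three kinds of elements:
\begin{enumerate}[(1),topsep=2pt,itemsep=0pt]
\item one for every agent;
\item one for every vertex of $G_k$;
\item an element $\big(r,\{(u,\xi),(v,\eta)\}\big)$ for every resource $r$ and all members $u\ne v$ of $r$ with suffixes $\xi,\eta$ that clash at $r$.
\end{enumerate}
Each vertex $(u,x,z)$ of $G_k$ becomes a hyperedge. It contains the element of $u$, its own element, and all elements of the form $\big(z_a,\{(u,x_{\ge a}),(v,\eta)\}\big)$ with $a\in[k]$. Two hyperedges intersect exactly if the corresponding vertices are adjacent. So maximal matchings correspond to maximal independent sets of $G_k$.

For given $a$ and $v$, condition (C1) leaves at most $q^2$ choices for $\eta$. The rank is therefore at most $2+kw^4q^2\le w^{13}=(4k)^{26}$. By \eqref{eq:size}, the number of nodes is at most $(1+w^{13})\,w^{15k}\le w^{22k}$. We take the largest $k$ with $w^{22k}\le n$ and add isolated elements to reach $n$ nodes. Then $k=\Theta(\log n/\log\log n)$, and the rank is at most $\log^{26}n$ for large $n$.

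Next, let $U$ and $t^v$ be as in the proof of Lemma~\ref{lem:hiding}. Consider the subnetwork induced by the hyperedges of the agents in $U$ and by the elements that involve only agents in $U$. By \eqref{eq:invariant}, adding $t^v$ to all vectors and suffixes of each agent $v\in U$ is an automorphism of this subnetwork. The subnetwork contains all nodes within distance $2\rho$ of any hyperedge of $u$. Hence, under the assumptions of Lemma~\ref{lem:hiding}, the hyperedges $(u,x,z)$ and $(u,x+t,z)$ have isomorphic $2\rho$-views.

Finally, let $J$ be the set of selected hyperedges that intersect no other selected hyperedge. Membership in $J$ is determined by the outputs within distance $2$. The proof of Lemma~\ref{lem:views} thus shows that hyperedges with isomorphic $(T+2)$-views belong to $J$ with the same probability. For $\rho=T+1$ we have $2\rho\ge T+2$, so the proof of Theorem~\ref{thm:quant} applies unchanged. It bounds the success probability by $\frac76q^{-(k-T-2)}$, which is $n^{-\Omega(1)}$ for $T\le k/2-2$.
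\end{proof}

\appendix

\section{The Skeleton}\label{app:skeleton}

\begin{proof}[Proof of Lemma~\ref{lem:skeleton}]
We use the deletion method of Erd\H{o}s \cite{Erdos59}. Recall that $w=16k^2\ge64$, so $k\le w/32$. Start with $N:=wM=16k^2M$ agents and with sets $R_a$ of the sizes in (S1). Note that $M\le|R_a|\le kM$. For every level $a$, every agent makes $w$ \emph{picks}, each an independent and uniformly random element of $R_a$. This gives a bipartite multigraph with one edge per pick.

\paragraph{Expansion} If (S4) fails, then there are a level $a$, a set $F\subseteq R_a$ with $|F|\ge M$, and a set of $kM$ agents all of whose $wkM$ picks in $R_a$ miss $F$. Each pick misses $F$ with probability at most $1-1/k$. By a union bound, (S4) fails with probability at most
\[
k\cdot2^{kM}\cdot2^{N}\cdot(1-1/k)^{wkM}
\le k\cdot2^{33wM/32}\cdot e^{-wM}
\le k\cdot e^{-wM/4}<\tfrac14.
\]

\paragraph{Degrees} Call a resource \emph{crowded} if it receives more than $w^4$ picks. For a fixed pick, the expected number of other picks of the same resource is at most $wN/M=w^2$. By Markov's inequality, this resource is crowded with probability at most $w^{-2}$. An agent makes $kw$ picks, so it picks a crowded resource with probability at most $k/w\le1/32$.

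\paragraph{Short Cycles} We count two parallel edges as a cycle of length $2$. A cycle of length $2i$ is described by $i$ distinct agents and two distinct picks of each. These $2i$ picks must coincide in $i$ prescribed disjoint pairs, which happens with probability at most $M^{-i}$. So the expected number of cycles of length at most $4k$ is at most
\[
\sum_{i=1}^{2k}N^i(kw)^{2i}M^{-i}
=\sum_{i=1}^{2k}\Big(\frac{w^4}{16}\Big)^{i}
\le w^{8k}=M\le\frac N{32}.
\]

\paragraph{Wrap-Up} Delete every agent that picks a crowded resource, and one agent from every cycle of length at most $4k$. The expected number of deleted agents is at most $N/16$, so it exceeds $N/8$ with probability at most $1/2$. Hence, with positive probability, (S4) holds and at least $\frac78N=14k^2M$ agents remain. Fix such a choice, and let $A$ be the set of remaining agents.

Deleting agents preserves (S4), and (S1) and (S3) hold by construction. No parallel edges are left, so every agent in $A$ has exactly $w$ neighbors in each level. No crowded resource has a neighbor in $A$. This gives (S2).
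\end{proof}

\end{document}
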